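\documentclass[reqno]{amsart}

\theoremstyle{plain}
  \newtheorem{theorem}{Theorem}
  \newtheorem{lemma}{Lemma}
  \newtheorem{proposition}{Proposition}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Waring's problem for the group of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Fix four non-trivial group words, none of which is a proper power. We show that, on a closed connected
  manifold of dimension at least three, every diffeomorphism isotopic to the identity is a product of one value
  of each of these words. Three words suffice if the dimension is not four, and two suffice if it is odd.
  Near any given diffeomorphism the arguments of the words can be chosen to vary smoothly.
  Arbitrary non-trivial words require at most twice as many factors.
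\end{abstract}

\maketitle

\section{Introduction and statement of the result}\label{S:intro}

Let $M$ be a closed connected smooth manifold of dimension $n\geq2$, and let $G=\Diff^\infty(M)_o$ be the
identity component of its diffeomorphism group, regarded as a Fr\'echet--Lie group. For an open subset
$U\subseteq M$ we write $G(U)$ for the group of diffeomorphisms which can be joined to the identity by an
isotopy with compact support in $U$. Commutators are written $[a,b]=aba^{-1}b^{-1}$.

A \emph{word} is an element $w$ of the free group on generators $x_1,\dotsc,x_d$. Substituting diffeomorphisms
for the generators defines a smooth map $w\colon G^d\to G$. Its image $w(G)$ is invariant under conjugation.
We call $w$ \emph{indivisible} if it is non-trivial and not a proper power. Given words $w_1,\dotsc,w_N$, where
$w_i$ involves $d_i$ generators, we consider the map
\begin{align}\label{E:W}
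W&\colon G^{d_1}\times\cdots\times G^{d_N}\to G,
\\\notag
W(\mathbf g_1,\dotsc,\mathbf g_N)&:=w_1(\mathbf g_1)\cdots w_N(\mathbf g_N).
\end{align}
Waring's problem asks for a number $N$, independent of the words, for which $W$ is onto.
We will also ask for a \emph{smooth local right inverse at $g\in G$}. By this we mean a smooth map $\sigma$,
defined on an open neighborhood $\mathcal U$ of $g$, such that $W\circ\sigma=\id_{\mathcal U}$.

We prove the following two theorems.

\begin{theorem}\label{T:main}
Suppose $n\geq3$, and set
$$
N:=\begin{cases}
2&\text{if $n$ is odd,}\\
3&\text{if $n\geq6$ is even,}\\
4&\text{if $n=4$.}
\end{cases}
$$
Then, for all indivisible words $w_1,\dotsc,w_N$,
$$
w_1(G)\cdots w_N(G)=G,
$$
and the map $W$, see \eqref{E:W}, has a smooth local right inverse at every $g\in G$.
The same holds with $N=2$ whenever $n\geq2$ and $M$ carries a Morse function without critical points of
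index $n/2$.
\end{theorem}

Thus two words suffice on all spheres $S^n$, $n\geq2$, and on all $3$-manifolds. Surfaces have to be excluded
in general. By a theorem of Bowden, Hensel and Webb \cite{BHW22}, the group $G$ is not uniformly perfect if
$M$ is an orientable surface of positive genus, so no $N$ works for the commutator word. Near the identity
there is no such exception.

\begin{theorem}\label{T:local}
Suppose $n\geq2$ and $N=3$. Then, for all indivisible words $w_1,w_2,w_3$, the map $W$ has a smooth local
right inverse at the identity.
\end{theorem}

The product of two non-trivial words in disjoint sets of generators is indivisible. Hence both theorems hold
for \emph{arbitrary} non-trivial words if $N$ is doubled. For instance, on a manifold of odd dimension
$n\geq3$ we have $w_1(G)w_2(G)w_3(G)w_4(G)=G$ for any four non-trivial words. We do not claim that these
numbers are optimal.

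For the commutator word these questions have a long history. The group $G$ is perfect and simple, and each
$G(U)$ is perfect, by work of Herman, Thurston, Mather and Epstein, see \cite{T74,E70,B97}. Haller, Rybicki
and Teichmann \cite{HRT13} wrote every diffeomorphism near the identity as a product of four commutators whose
entries vary smoothly. We will use their result to obtain smooth dependence. Uniform perfectness was proved by
Burago, Ivanov and Polterovich \cite{BIP08} for spheres and $3$-manifolds, and by Tsuboi \cite{T08,T12} in
all dimensions other than $2$ and $4$. These papers leave dimension four open.

For general words one obtains a bound from Tsuboi's uniform simplicity theorem \cite{T09}, on the manifolds to
which it applies, because $w(G)$ contains a non-trivial conjugacy class. This bound grows with the dimension,
and so must every bound valid for all conjugacy classes. Indeed, a fixed point free diffeomorphism of the
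torus $T^n$ is not a product of $n$ diffeomorphisms supported in balls, since $n$ balls do not cover $T^n$.

Theorem~\ref{T:main} is modelled on the solution of Waring's problem for finite simple groups. There three
factors suffice by Shalev \cite{S09}, and two by Larsen, Shalev and Tiep \cite{LST11}, provided the group is
large in terms of the words. In a fixed compact Lie group the picture is different, for Thom \cite{Th13} found
non-trivial words whose values on $U(n)$ all lie in a prescribed neighborhood of the identity. Indivisible
words are known to be surjective on infinite symmetric groups, see \cite{L90,DM99}. Bhat and Vlamis
\cite{BV23} ask about the width of words in homeomorphism groups.

The proof has two parts. The first shows that one indivisible word represents every diffeomorphism supported
in a product region $\Sigma\times(-1,1)$, up to a fixed error supported near the boundary of that region. To
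this end we solve equations in a one-relator group one at a time, in the order given by a left ordering. This
device is familiar from the work of Duncan and Howie \cite{DH91} and from the stackings of Louder and Wilton
\cite{LW17}. Unwanted terms are then removed by the displacement trick, cf.\ \cite{BIP08}. The second part
writes every diffeomorphism as a product of at most four diffeomorphisms supported in product regions. It
exploits diffeomorphisms preserving a family of lines, in the spirit of \cite{HT03,HRT13}.

Section~\ref{S:wreath} contains the algebraic argument, see Proposition~\ref{P:wreath}. We transfer it to
manifolds in Section~\ref{S:shell}, see Proposition~\ref{P:shell}. The fragmentation result,
Proposition~\ref{P:frag}, is proved in Section~\ref{S:frag}. In Section~\ref{S:error} we remove the error terms
and obtain Theorem~\ref{T:local}, as well as the cases $N=3$ and $N=4$ of Theorem~\ref{T:main}. The case $N=2$
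is treated in Section~\ref{S:two}.

\section{An equation in a wreath product}\label{S:wreath}

Fix an indivisible word $w$. Conjugating $w$ and renaming generators affects none of the assertions below. We
may thus assume that $w=y_L\cdots y_1$ is cyclically reduced, $y_k\in\{x_1^{\pm1},\dotsc,x_d^{\pm1}\}$, and
that $x_1$ occurs in it. Put $P_k:=y_k\cdots y_1$, $0\leq k\leq L$. Let $O$ be the set of all $k$ such that
$y_k=x_1^{\varepsilon_k}$ with $\varepsilon_k=\pm1$. For $k\in O$ set
$$
\pi_k:=\begin{cases}P_{k-1}&\text{if $\varepsilon_k=1$,}\\P_k&\text{if $\varepsilon_k=-1$.}\end{cases}
$$
For elements $\xi_1,\dotsc,\xi_d,s$ of any group we then have
\begin{equation}\label{E:fox}
w(\xi_1s,\xi_2,\dotsc,\xi_d)=w(\xi)\prod_{k\in O}\pi_k(\xi)^{-1}s^{\varepsilon_k}\pi_k(\xi).
\end{equation}
In products over $O$ the index always decreases from left to right.

Let $Q=\langle x_1,\dotsc,x_d\mid w\rangle$. We need two classical facts about this group. First, since $w$ is
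indivisible, $Q$ is locally indicable \cite{Br84,H82}, and therefore has a total order which is invariant under
left multiplication \cite{BH72}. We fix such an order. Second, no proper non-empty subword of $w$ is trivial in
$Q$, see \cite{W72}. Thus $P_0,\dotsc,P_{L-1}$ are distinct in $Q$. Since $w$ is cyclically reduced, it follows
that the elements $\pi_k$, $k\in O$, are distinct in $Q$ too.

We say that $q\in Q$ is \emph{incident} to $e\in Q$ if $e=\pi_kq$ for some $k\in O$. This $k$ is then unique.
Set
$$
e(q):=\max_{k\in O}\pi_kq.
$$

\begin{lemma}\label{L:top}
Every $q'\neq q$ which is incident to $e(q)$ satisfies $q'>q$.
\end{lemma}

\begin{proof}
For some $k$ we have $\pi_kq'=e(q)\geq\pi_kq$, whence $q'\geq q$.
\end{proof}

Let $H$ be a perfect group, put $B:=\bigoplus_{j\in\Z}H$, and consider the wreath product
$\Lambda:=B\rtimes\langle\theta\rangle$, where $(\theta\beta\theta^{-1})_{j+1}=\beta_j$. We identify $H$ with the
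summand $j=0$. The \emph{total} of $\beta\in B$ is the product $\cdots\beta_1\beta_0\beta_{-1}\cdots\in H$.

\begin{lemma}\label{L:conj}
Let $\beta\in B$ and $\nu\geq1$. If $\,\cdots\beta_{j+\nu}\beta_j\beta_{j-\nu}\cdots=1$ for all $j$, then
$\theta^\nu\beta=h\theta^\nu h^{-1}$, where $h\in B$ is given by $h_j:=\beta_{j-\nu}\beta_{j-2\nu}\cdots$.
\end{lemma}

\begin{proof}
By assumption, $h$ has finite support. The relation $h_{j+\nu}=\beta_jh_j$ means
$\theta^{-\nu}h\theta^\nu=\beta h$.
\end{proof}

A \emph{block} is an element $\beta\in B$ supported in four consecutive positions, of the form
$$
(\beta_j,\beta_{j+1},\beta_{j+2},\beta_{j+3})=(b^{-1},a^{-1},b,a),\qquad a,b\in H.
$$
Its total is $[a,b]$. A \emph{string} is a product of blocks occupying disjoint sets of positions. Shifts and
inverses of strings are strings. Since $H$ is perfect, every element of $H$ is the total of a string. On the
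other hand, every string satisfies the assumption of Lemma~\ref{L:conj} with $\nu=2$. Hence strings can cancel
any total when $\nu=1$, while they do not change the conjugacy class of $\theta^2$.

For a finitely supported map $s\colon Q\to\Lambda$ we define
$$
\partial s\colon Q\to\Lambda,\qquad\partial s(q):=\prod_{k\in O}s(\pi_kq)^{\varepsilon_k}.
$$

\begin{proposition}\label{P:wreath}
There exist a finite set $E\subseteq Q$ and a finitely supported function $\nu\colon Q\to\Z$ with $\nu(1)=0$,
both independent of $H$, which have the following property. For every $u\in H$ there are a map
$s\colon Q\to\Lambda$ supported in $E$, and elements $h(q)\in B$, such that
$$
\partial s(1)=u\qquad\text{and}\qquad\partial s(q)=h(q)\theta^{\nu(q)}h(q)^{-1}\quad\text{for all $q\neq1$.}
$$
\end{proposition}

\begin{proof}
Let $J_1$ be the set of all $q\neq1$ which are incident to $e(1)$. Let $J_2$ be the set of all $q\notin J_1$
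which are incident to some element of $e(J_1)$. These sets are finite, and all their elements are greater than
$1$ by Lemma~\ref{L:top}. Put $J:=\{1\}\cup J_1\cup J_2$ and $E:=e(J)$.

We first choose $\mu\colon Q\to\Z$, supported in $E$, so that the function
$$
\nu(q):=\sum_{k\in O}\varepsilon_k\,\mu(\pi_kq)
$$
equals $0$ at $1$, equals $1$ on $J_1$, and equals $2$ on $J_2$. This linear system is triangular. Indeed, the
unknown $\mu(e(q))$ has coefficient $\pm1$ in the equation for $q$, and by Lemma~\ref{L:top} it does not appear
in the equations for smaller elements of $J$. Hence there is an integral solution.

We look for $s$ in the form $s(e)=\theta^{\mu(e)}\beta(e)$, where $\beta\colon Q\to B$ is supported in
$\{e(1)\}\cup e(J_1)$. Moving all powers of $\theta$ to the left gives $\partial s(q)=\theta^{\nu(q)}\gamma(q)$,
where
\begin{equation}\label{E:gamma}
\gamma(q)=\prod_{k\in O}\theta^{c(k,q)}\,\beta(\pi_kq)^{\varepsilon_k}\,\theta^{-c(k,q)}\in B.
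\end{equation}
The integers $c(k,q)$ are bounded and do not depend on $\beta$.

By Lemma~\ref{L:top}, only $\beta(e(1))$ contributes to $\gamma(1)$. We choose it so that $\gamma(1)=u$. Then we
choose $\beta(e(q))$ for $q\in J_1$, in increasing order. When we arrive at $q$, all other factors of
$\gamma(q)$ have been fixed, again by Lemma~\ref{L:top}. Let $f\in H$ be the total of their product. We take for
$\beta(e(q))$ a string whose contribution to $\gamma(q)$ has total $f^{-1}$. We place this string so far to the
right that, in each of the products \eqref{E:gamma}, its positions exceed those of all contributions chosen
earlier. Then $\gamma(q)$ has total $1$.

For $q\in J_1$ we have $\nu(q)=1$, and Lemma~\ref{L:conj} provides $h(q)$. An element $q\in J_2$ is not incident
to $e(1)$, so $\gamma(q)$ is a product of strings occupying disjoint positions. It is therefore a string. Since
$\nu(q)=2$, Lemma~\ref{L:conj} applies again. For $q\notin J$ we have $\gamma(q)=1$, and we put $h(q):=1$.
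\end{proof}

Apart from group operations, the proof uses only one kind of step: for each $q\in J_1$ an element of $H$ is
written as a product of commutators. This observation will give us smooth dependence on $u$.

\section{Word values on shells}\label{S:shell}

Fix a Riemannian metric and a self-indexing Morse function $\psi$ on $M$, see \cite{Mi65}. If $M$ has a Morse
function without critical points of index $n/2$, we choose $\psi$ to be of this kind. For odd $n$ this is
automatic. Let $\Sigma$ be the level set of $\psi$ at height $\lfloor n/2\rfloor+1/2$. Let $K^-$ and $K^+$ be
the unions of the gradient trajectories which stay below and above $\Sigma$, respectively. These are disjoint
compact sets. Put $K:=K^-\cup K^+$. The gradient flow provides a diffeomorphism
$$
\Sigma\times\R\cong M\setminus K.
$$
We denote the second coordinate by $t$, and extend it by $t=\pm\infty$ on $K^\pm$. The sets $\{\pm t\geq T\}$
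are compact and form a neighborhood basis of $K^\pm$. We let $\Diff^\infty_c(\R)$ act on the coordinate $t$, and
so regard it as a subgroup of $G$.

The set $K^-$ is the union of the descending manifolds of the critical points below $\Sigma$, and $K^+$ is the
union of the ascending manifolds of the critical points above $\Sigma$. Let $m$ be the largest dimension of these
finitely many immersed manifolds. Then
\begin{equation}\label{E:dim}
2m\leq n,\quad\text{and $2m<n$ if $\psi$ has no critical point of index $n/2$.}
\end{equation}

A \emph{spine} is a set of the form $h(K)$ with $h\in G$. A \emph{shell} is an open set of the form
$h(\Sigma\times(-T,T))$ with $h\in G$ and $0<T<\infty$. Every compact set in the complement of a spine is
contained in a shell.

By a \emph{family in $G(U)$} we mean a smooth map $u\colon\mathcal U\to G$, defined on an open subset
$\mathcal U\subseteq G$, whose values lie in $G(U)$ and have support in one compact subset of $U$.
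Let $A$ be a shell. We call $\tau\in G$ \emph{admissible for $(w,A)$} if it is the identity on $A$ and has the
following property. For every family $u\colon\mathcal U\to G$ in $G(A)$, each point of $\mathcal U$ has a
neighborhood $\mathcal V$ on which there is a smooth map $\sigma\colon\mathcal V\to G^d$ with
$$
w(\sigma(g))=\tau\,u(g),\qquad g\in\mathcal V.
$$
In particular, $\tau\,G(A)\subseteq w(G)$. Note that $\tau$ commutes with $G(A)$.

\begin{lemma}\label{L:real}
Let $C\subseteq Q$ be a finite set containing $1$, and put
$$
R:=\{P_kq:q\in C,\ 0\leq k\leq L\}.
$$
Then there exist an increasing injection $\iota\colon R\to6\Z$ with $\iota(1)=0$, and
$\xi\in\Diff^\infty_c(\R)^d$, with the following property. For $q\in C$ and $0\leq k\leq L$, the diffeomorphism
$P_k(\xi)$ maps $I_q:=[\iota(q)-2,\iota(q)+2]$ onto $I_{P_kq}$ by a translation. In particular, $w(\xi)$ is the
identity on $I_q$.
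\end{lemma}

\begin{proof}
Choose any such $\iota$. Whenever $q$ and $x_iq$ both lie in $R$, let $\xi_i$ translate $I_q$ onto $I_{x_iq}$.
Since the order on $Q$ is left invariant, this partial map is increasing. It is defined on finitely many disjoint
compact intervals, so it extends to an element of $\Diff^\infty_c(\R)$.
\end{proof}

\begin{proposition}\label{P:shell}
Let $w$ be an indivisible word, $A$ a shell, $U$ a neighborhood of $\partial A$, and $\varepsilon>0$. Then there
exists $\tau\in G$ which is admissible for $(w,A)$. It may be chosen to be the time one map of a time dependent
vector field which is supported in $U\setminus A$ and has length less than $\varepsilon$ everywhere.
\end{proposition}

\begin{proof}
We first construct an admissible $\tau\in\Diff^\infty_c(\R)$ for $A=\Sigma\times(-1,1)$. The group $H:=G(A)$ is
perfect. Choose $\theta\in\Diff^\infty_c(\R)$, supported in $(-2,2)$, with $\theta(-1)>1$. The sets
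$\theta^j(A)$, $j\in\Z$, are mutually disjoint. Hence the wreath product $\Lambda$ acts on $\Sigma\times(-2,2)$,
the $j$-th summand acting as $\theta^jH\theta^{-j}$.

Let $E$ and $\nu$ be as in Proposition~\ref{P:wreath}, and let $C$ be the set of all $q$ which are incident to
some element of $E$. Then $1\in C$. Choose $\iota$ and $\xi$ as in Lemma~\ref{L:real}, and note that
$E\subseteq R$. For $v\in\Lambda$ and $q\in R$, let $v^{(q)}\in G$ be the translate of $v$ which is supported in
$\Sigma\times I_q$. Define
$$
\tau:=w(\xi)\prod_{q\in C}\bigl(\theta^{\nu(q)}\bigr)^{(q)}\in\Diff^\infty_c(\R).
$$
Since $\nu(1)=0$, this is the identity on $[-2,2]$.

Given $u\in H$, take $s$ and $h(q)$ from Proposition~\ref{P:wreath} and put
$$
\hat s:=\prod_{e\in E}s(e)^{(e)},\qquad\hat h:=\prod_{q\in C\setminus\{1\}}h(q)^{(q)}.
$$
For $e\in E$ and $k\in O$ we have $\pi_k^{-1}e\in C$, so Lemma~\ref{L:real} gives
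$\pi_k(\xi)^{-1}v^{(e)}\pi_k(\xi)=v^{(\pi_k^{-1}e)}$. Moreover, $w(\xi)$ commutes with $v^{(q)}$ for $q\in C$.
Using \eqref{E:fox} we obtain
$$
w(\xi_1\hat s,\xi_2,\dotsc,\xi_d)=w(\xi)\prod_{q\in C}\partial s(q)^{(q)}=\hat h\,\tau u\,\hat h^{-1}.
$$
Conjugating the arguments by $\hat h^{-1}$ exhibits $\tau u$ as a value of $w$.

Now let $u$ vary in a family in $G(A)$, and fix a parameter $g_0$. In view of the remark following
Proposition~\ref{P:wreath}, it suffices to write an arbitrary family $f$ in $G(A)$, near $g_0$, as a product of
commutators of families in $G(A)$. We have $f(g)=f(g_0)\cdot f(g_0)^{-1}f(g)$, and the constant factor is a
product of commutators. The second factor is supported in a compact subset of an open set $V_1$ with
$\bar V_1\subseteq V_2$, where $V_2$ is open and $\bar V_2\subseteq A$. According to
\cite[Proposition~4]{HRT13}, every element of $\Diff^\infty_c(V_1)$ close to the identity is a product of
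$6(n+1)$ commutators $[a_i,\exp(X_i)]$. Here the $X_i$ are fixed vector fields supported in $V_2$, and the
$a_i\in\Diff^\infty_c(V_2)$ depend smoothly on the element and are trivial at the identity. This is what we
need. Thus $\tau$ is admissible.

Admissibility is preserved if $\tau$ is conjugated and $A$ is moved accordingly. Given $T,\delta>0$, we conjugate
by an element of $\Diff^\infty_c(\R)$ which maps $[-1,1]$ onto $[-T,T]$ and $\supp(\tau)$ into
$(-T-\delta,T+\delta)$. We obtain a diffeomorphism which is admissible for $\Sigma\times(-T,T)$. The linear
isotopy joining it to the identity is generated by a vector field supported in $\{T\leq|t|\leq T+\delta\}$, of
length at most $\delta|\partial_t|$. For $A=h(\Sigma\times(-T,T))$ it remains to conjugate by $h$ and to choose
$\delta$ sufficiently small.
\end{proof}

\section{Fragmentation along lines}\label{S:frag}

If $u\in G(M\setminus h(K))$, then $u\in G(M\setminus h'(K))$ for all $h'$ close to $h$. We will use this
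repeatedly to put spines into general position.

\begin{lemma}\label{L:gp}
Suppose each of $Z_1,\dotsc,Z_r\subseteq\R^{n-1}$ is covered by countably many smooth images of manifolds of
dimension at most $m$, and assume $rm<(r-1)(n-1)$. Then $\bigcap_i(Z_i+v_i)=\emptyset$ for almost all
$(v_1,\dotsc,v_r)\in(\R^{n-1})^r$.
\end{lemma}

\begin{proof}
The exceptional tuples have the form $(y-z_1,\dotsc,y-z_r)$ with $y\in\R^{n-1}$ and $z_i\in Z_i$. They are
covered by countably many smooth images of manifolds of dimension at most $n-1+rm<r(n-1)$.
\end{proof}

\begin{proposition}\label{P:frag}
Suppose $r\geq2$ and $rm<(r-1)(n-1)$. Then every $g\in G$ can be written as
\begin{equation}\label{E:frag}
g=u_1\cdots u_r,\qquad u_i\in G(M\setminus h_i(K)),\quad h_i\in G.
\end{equation}
Moreover, $h_{r-1}$ and $h_r$ may be chosen in any given open neighborhood $\mathcal O$ of the identity.
\end{proposition}

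\begin{proof}
Call a vector field \emph{vertical} if it has the form $Y=\eta\,\partial_n$, $\eta\in C^\infty_c(\R^n)$, in some
chart $\R^n\subseteq M$, and vanishes outside this chart. The time one maps of vertical vector fields generate a
non-trivial normal subgroup of $G$. As $G$ is simple, they generate $G$. The identity has a presentation
\eqref{E:frag}. It therefore suffices to show that $\exp(Y)g$ has such a presentation, with
$h_{r-1},h_r\in\mathcal O$, whenever $g$ has one and $Y$ is vertical.

Put $X_i:=h_i(K)$ for $i<r$, and $X_r:=gh_r(K)$. Let $D\subseteq\R^n$ be a closed cube containing $\supp(Y)$, and
let $\pr\colon\R^n\to\R^{n-1}$ forget the last coordinate. A small translation in $\R^{n-1}\times0$, cut off
outside a neighborhood of $D$, is an element of $G$ close to the identity. Moving each $X_i$ by such an element
amounts to a small change of $h_i$. By Lemma~\ref{L:gp} we may thus assume that the compact sets
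$Z_i:=\pr(X_i\cap D)$ have empty intersection.

Choose a partition of unity $\lambda_1,\dotsc,\lambda_r$ on $\R^{n-1}$ with $\supp(\lambda_i)\cap Z_i=\emptyset$.
The vector fields $Y_i:=(\lambda_i\circ\pr)Y$ commute, because $\lambda_i\circ\pr$ is constant along $Y$. Hence
the diffeomorphisms $e_i:=\exp(Y_i)$ commute too, and
$$
\exp(Y)=e_1\cdots e_r,\qquad e_i\in G(M\setminus X_i).
$$
Set $f_i:=e_{i+1}\cdots e_{r-1}$ for $1\leq i<r$, so that $f_{r-1}=\id$. Since $f_{i-1}=f_ie_i$, the following
product telescopes:
$$
\exp(Y)\,g=\bigl(f_1e_1u_1f_1^{-1}\bigr)\cdots\bigl(f_{r-1}e_{r-1}u_{r-1}f_{r-1}^{-1}\bigr)\cdot\bigl(u_r\,g^{-1}e_rg\bigr).
$$
For $i<r$ the $i$-th factor lies in $G(M\setminus f_ih_i(K))$, and the last factor lies in
$G(M\setminus h_r(K))$. This is a presentation of the required form, with the same $h_{r-1}$ and $h_r$.
\end{proof}

By \eqref{E:dim}, the proposition applies with $r=4$ if $n\geq3$. It applies with $r=3$ if $n\geq5$ or $2m<n$.
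For odd $n$, related decompositions into three factors were obtained by other means in \cite{BIP08,T08}.

\section{Removing the error terms}\label{S:error}

Each factor in \eqref{E:frag} becomes a word value once it is multiplied by an admissible diffeomorphism. The
inverse of that diffeomorphism will be distributed among the other factors.

\begin{lemma}\label{L:short}
Let $U_1,\dotsc,U_l$ be open sets covering a compact set $D\subseteq M$. Then the following holds for all
sufficiently small $\varepsilon>0$. If $\phi$ is the time one map of a time dependent vector field $X$ which is
supported in $D$ and has length less than $\varepsilon$, then $\phi=z_1\cdots z_l$, where $z_i\in G(U_i)$ moves no
point further than $2\varepsilon$.
\end{lemma}

\begin{proof}
Fix functions $\lambda_i\geq0$, compactly supported in $U_i$, whose sum equals $1$ on $D$. Let $\phi_i^s$ be the
flow of $(\lambda_1+\cdots+\lambda_i)X$. The isotopy $(\phi_{i-1}^s)^{-1}\phi_i^s$, $0\leq s\leq1$, is supported
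within distance $\varepsilon$ of $\supp(\lambda_i)$. Take $z_i$ to be its endpoint.
\end{proof}

\begin{proposition}\label{P:main}
Let $r\geq3$, and suppose $g=u_1\cdots u_r$, where $u_i\in G(M\setminus K_i)$ and each $K_i$ is a spine. Then, for
all indivisible words $w_1,\dotsc,w_r$, the map $W$ has a smooth local right inverse at $g$.
\end{proposition}

\begin{proof}
Given a factorization $g=a_1\cdots a_r$, we write $b_i:=a_{i+1}\cdots a_r$. For all $v_i\in G$,
\begin{equation}\label{E:move}
(a_1v_1)\cdots(a_rv_r)=g\,(b_1^{-1}v_1b_1)\cdots(b_r^{-1}v_rb_r).
\end{equation}
We start with $a_i=u_i$. Since $2m\leq n$, two spines in general position meet in at most countably many points,
and a third one misses these. Perturbing the $K_i$, we may thus assume $\bigcap_ib_i^{-1}(K_i)=\emptyset$. Hence
there are shells $A_i\subseteq M\setminus K_i$ such that $a_i\in G(A_i)$ and
\begin{equation}\label{E:cover}
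M=b_1^{-1}(A_1)\cup\cdots\cup b_r^{-1}(A_r).
\end{equation}
Condition \eqref{E:cover} survives $C^0$-small changes of the factorization.

We now change the factorization $r$ times, keeping the shells fixed and preserving \eqref{E:cover}. After the
$j$-th step we will have $a_i\in\tau_iG(A_i)$ for $i\leq j$, with $\tau_i$ admissible for $(w_i,A_i)$, and
$a_i\in G(A_i)$ for $i>j$.

Consider the $j$-th step. The set $b_j^{-1}(\partial A_j)$ misses $b_j^{-1}(A_j)$. By \eqref{E:cover} it has a
compact neighborhood $D$ which is covered by the sets $b_i^{-1}(A_i)$, $i\neq j$. Proposition~\ref{P:shell}
provides an admissible $\tau_j$ such that Lemma~\ref{L:short} applies to $b_j^{-1}\tau_jb_j$, with $\varepsilon$ as
small as we wish. Ordering the covering suitably, we get
$$
b_j^{-1}\tau_jb_j=z_{j-1}\cdots z_1\,z_r\cdots z_{j+1},\qquad z_i\in G(b_i^{-1}(A_i)).
$$
Put $v_j:=\tau_j$, and $v_i:=b_iz_i^{-1}b_i^{-1}\in G(A_i)$ for $i\neq j$. By \eqref{E:move}, the product of the
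$a_iv_i$ is again $g$. This factorization has the required form, since $\tau_j$ commutes with $a_j$. It satisfies
\eqref{E:cover} if $\varepsilon$ is sufficiently small.

After $r$ steps we have $a_i=\tau_ic_i$ with $c_i\in G(A_i)$, for all $i$. Choose an open covering
$U_1,\dotsc,U_r$ of $M$ with $\bar U_i\subseteq b_i^{-1}(A_i)$. By the smooth fragmentation lemma
\cite[Proposition~3]{HRT13}, every diffeomorphism close to the identity is a product of elements of
$\Diff^\infty_c(U_1),\dotsc,\Diff^\infty_c(U_r)$ which depend smoothly on it and are trivial at the identity. We
apply this to $g^{-1}g'$, where $g'$ lies in a small connected neighborhood of $g$. In view of \eqref{E:move}, we
obtain families $v_i$ in $G(A_i)$ such that
$$
g'=\bigl(\tau_1c_1v_1(g')\bigr)\cdots\bigl(\tau_rc_rv_r(g')\bigr).
$$
As $\tau_i$ is admissible, the $i$-th factor equals $w_i(\sigma_i(g'))$ for a smooth map $\sigma_i$ defined near
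$g$.
\end{proof}

Taking $r=3$ and $u_1=u_2=u_3=\id$ proves Theorem~\ref{T:local}. Together with Proposition~\ref{P:frag} we obtain
Theorem~\ref{T:main} in the cases $N=3$ and $N=4$.

\section{Reducing the number of factors}\label{S:two}

A single word can account for two factors at once, provided we tolerate an error near $K$.

\begin{lemma}\label{L:two}
Let $w$ be an indivisible word and $U$ an open neighborhood of $K$. Let $u^-$ be a family in $G(M\setminus K^+)$
and $u^+$ a family in $G(M\setminus K^-)$, both defined near $g_0$. Then, near $g_0$, there exist a smooth map
$\sigma$ into $G^d$ and a family $f$ in $G(U)$ such that
$$
w(\sigma(g))=f(g)\,u^-(g)\,u^+(g).
$$
\end{lemma}

\begin{proof}
We use the notation of Section~\ref{S:wreath}. If $x_1$ occurs only once in $w$, we can solve for it, setting the
other generators equal to the identity, and take $f=\id$. So assume that $O$ has at least two elements.

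Restrict the parameter to a small connected neighborhood of $g_0$. For large $T$ we then have
$u^+\in G(\{t>-T\})$, $u^-\in G(\{t<T\})$, and $\{|t|\geq T\}\subseteq U$. Rescaling the coordinate $t$, we may
assume $T=2$. Let $H^\pm$ be the group of diffeomorphisms which can be joined to the identity by an isotopy
supported in $\{\pm t\geq2\}$. Then $H^+$ commutes with $H^-$ and with $u^-$, while $H^-$ commutes with $u^+$.

Apply Lemma~\ref{L:real} with $C=\{1\}$. Since $w(\xi)$ is the identity on $[-2,2]$, it lies in $H^+H^-$. The
numbers $t_k:=\iota(\pi_k)$, $k\in O$, are distinct multiples of $6$, and $\pi_k(\xi)$ translates $[-2,2]$ by
$t_k$. Let $t_{k_+}$ be the largest of them and $t_{k_-}$ the smallest. Set
$$
s^\pm:=\pi_{k_\pm}(\xi)\,(u^\pm)^{\varepsilon_{k_\pm}}\,\pi_{k_\pm}(\xi)^{-1}.
$$
Then $s^+\in G(\{t>t_{k_+}-2\})$. For $k\neq k_+$ we have $\pi_k(\xi)(2)=t_k+2<t_{k_+}-2$, and therefore
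$\pi_k(\xi)^{-1}s^+\pi_k(\xi)\in H^+$. In the same way, $\pi_k(\xi)^{-1}s^-\pi_k(\xi)\in H^-$ for $k\neq k_-$.

By \eqref{E:fox}, the value $w(\xi_1s^+s^-,\xi_2,\dotsc,\xi_d)$ is thus a product in which $u^+$ and $u^-$ appear
once each, and all other factors lie in $H^+$ or $H^-$. After a cyclic permutation of the factors it takes the
form $u^-e^+e^-u^+e$, with $e^\pm\in H^\pm$ and $e\in H^+H^-$. This equals $e^+u^-u^+e^-e$, which is conjugate to
$fu^-u^+$ with $f:=e^-ee^+\in H^+H^-\subseteq G(U)$. Conjugating the arguments of $w$ accordingly gives $\sigma$.
All these expressions are products of $(u^\pm)^{\pm1}$ and fixed diffeomorphisms, so they depend smoothly on the
parameter.
\end{proof}

It remains to prove Theorem~\ref{T:main} with $N=2$. In this case $2m<n$, see \eqref{E:dim}. Let $g\in G$. By
Proposition~\ref{P:frag} with $r=3$ we have $g=c\,u^-u^+$, where
$$
c\in G(M\setminus h_1(K)),\quad u^-\in G(M\setminus h_2(K^+)),\quad u^+\in G(M\setminus h_3(K^-)),
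$$
and $h_2,h_3$ are as close to the identity as we wish. Since $K^+$ and $K^-$ are disjoint, we may assume that
some $h\in G$ agrees with $h_2$ near $K^+$ and with $h_3$ near $K^-$. The assertion is invariant under
conjugation. Replacing $g$ by $h^{-1}gh$, we may therefore assume $u^\mp\in G(M\setminus K^\pm)$, and
$c\in G(M\setminus K')$ for some spine $K'$.

As $2m<n$, we can perturb $K'$ to be disjoint from $K$. Choose a shell $A\subseteq M\setminus K'$ such that
$K\subseteq A$ and $c\in G(A)$. Let $\tau$ be admissible for $(w_1,A)$, as provided by
Proposition~\ref{P:shell}. It is generated by a vector field supported outside $A$, so
$\tau\in G(M\setminus K)$.

For $g'$ close to $g$, smooth fragmentation yields families $v^\mp$ in $G(M\setminus K^\pm)$ with
$$
u^+g^{-1}g'(u^+)^{-1}=v^-(g')\,v^+(g').
$$
Thus $g'=c\cdot u^-v^-(g')\cdot v^+(g')u^+$. We apply Lemma~\ref{L:two} to the word $w_2$, the neighborhood $U=A$,
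and the families $\tau^{-1}u^-v^-$ and $v^+u^+$. This gives a smooth map $\sigma_2$ and a family $f$ in $G(A)$,
defined near $g$, such that
$$
w_2(\sigma_2(g'))=f(g')\,\tau^{-1}c^{-1}g'.
$$
Since $\tau$ is admissible, there is also a smooth map $\sigma_1$, defined near $g$, with
$$
w_1(\sigma_1(g'))=\tau\,c\,f(g')^{-1}.
$$
As $\tau$ commutes with $c$, we conclude that $w_1(\sigma_1(g'))\,w_2(\sigma_2(g'))=g'$ for all $g'$ near $g$.
Theorem~\ref{T:main} is now proved in all cases.

\begin{thebibliography}{XX}

\bibitem{B97}
  A. Banyaga,
  \emph{The structure of classical diffeomorphism groups,}
  Kluwer Academic Publishers, Dordrecht, 1997.

\bibitem{BV23}
  M. Bhat and N.G. Vlamis,
  \emph{Orientation-preserving homeomorphisms of Euclidean space are commutators,}
  arXiv:2311.00229.

\bibitem{BHW22}
  J. Bowden, S. Hensel and R. Webb,
  \emph{Quasi-morphisms on surface diffeomorphism groups,}
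  J. Amer. Math. Soc. \textbf{35}(2022), 211--231.

\bibitem{Br84}
  S.D. Brodski\u\i,
  \emph{Equations over groups, and groups with one defining relation,}
  Siberian Math. J. \textbf{25}(1984), 235--251.

\bibitem{BIP08}
  D. Burago, S. Ivanov and L. Polterovich,
  \emph{Conjugation-invariant norms on groups of geometric origin,}
  Adv. Stud. Pure Math. \textbf{52}(2008), 221--250.

\bibitem{BH72}
  R.G. Burns and V.W.D. Hale,
  \emph{A note on group rings of certain torsion-free groups,}
  Canad. Math. Bull. \textbf{15}(1972), 441--445.

\bibitem{DM99}
  R. Dougherty and J. Mycielski,
  \emph{Representations of infinite permutations by words (II),}
  Proc. Amer. Math. Soc. \textbf{127}(1999), 2233--2243.

\bibitem{DH91}
  A.J. Duncan and J. Howie,
  \emph{The genus problem for one-relator products of locally indicable groups,}
  Math. Z. \textbf{208}(1991), 225--237.

\bibitem{E70}
  D.B.A. Epstein,
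  \emph{The simplicity of certain groups of homeomorphisms,}
  Compositio Math. \textbf{22}(1970), 165--173.

\bibitem{HRT13}
  S. Haller, T. Rybicki and J. Teichmann,
  \emph{Smooth perfectness for the group of diffeomorphisms,}
  J. Geom. Mech. \textbf{5}(2013), 281--294. Propositions are numbered as in the arXiv version.

\bibitem{HT03}
  S. Haller and J. Teichmann,
  \emph{Smooth perfectness through decomposition of diffeomorphisms into fiber preserving ones,}
  Ann. Global Anal. Geom. \textbf{23}(2003), 53--63.

\bibitem{H82}
  J. Howie,
  \emph{On locally indicable groups,}
  Math. Z. \textbf{180}(1982), 445--461.

\bibitem{LST11}
  M. Larsen, A. Shalev and P.H. Tiep,
  \emph{The Waring problem for finite simple groups,}
  Ann. of Math. \textbf{174}(2011), 1885--1950.

\bibitem{LW17}
  L. Louder and H. Wilton,
  \emph{Stackings and the $W$-cycles conjecture,}
  Canad. Math. Bull. \textbf{60}(2017), 604--612.

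\bibitem{L90}
  R.C. Lyndon,
  \emph{Words and infinite permutations,}
  Mots, 143--152, Herm\`es, Paris, 1990.

\bibitem{Mi65}
  J. Milnor,
  \emph{Lectures on the $h$-cobordism theorem,}
  Princeton University Press, Princeton, N.J., 1965.

\bibitem{S09}
  A. Shalev,
  \emph{Word maps, conjugacy classes, and a noncommutative Waring-type theorem,}
  Ann. of Math. \textbf{170}(2009), 1383--1416.

\bibitem{Th13}
  A. Thom,
  \emph{Convergent sequences in discrete groups,}
  Canad. Math. Bull. \textbf{56}(2013), 424--433.

\bibitem{T74}
  W. Thurston,
  \emph{Foliations and groups of diffeomorphisms,}
  Bull. Amer. Math. Soc. \textbf{80}(1974), 304--307.

\bibitem{T08}
  T. Tsuboi,
  \emph{On the uniform perfectness of diffeomorphism groups,}
  Adv. Stud. Pure Math. \textbf{52}(2008), 505--524.

\bibitem{T09}
  T. Tsuboi,
  \emph{On the uniform simplicity of diffeomorphism groups,}
  Differential geometry, 43--55, World Sci. Publ., Hackensack, NJ, 2009.

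\bibitem{T12}
  T. Tsuboi,
  \emph{On the uniform perfectness of the groups of diffeomorphisms of even-dimensional manifolds,}
  Comment. Math. Helv. \textbf{87}(2012), 141--185.

\bibitem{W72}
  C.M. Weinbaum,
  \emph{On relators and diagrams for groups with one defining relation,}
  Illinois J. Math. \textbf{16}(1972), 308--322.

\end{thebibliography}
\end{document}
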